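\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\no}[1]{\lVert #1\rVert_{\Ob}}
\newcommand{\su}[1]{\lVert #1\rVert_{\infty}}

\begin{document}

\title{Estimation of the volume of a convex body\\ from noisy points in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Points are drawn uniformly from an unknown, nearly isotropic convex body in $\R^d$ and recorded with Gaussian errors of standard deviation $\sigma$ in each coordinate. We determine how many are needed to estimate the volume. For $d^{-1/2}\le\sigma\le1$ the answer is $\exp(\sigma d)$, up to logarithmic factors in the exponent. Thus a subexponential sample suffices for accurate data, while any fixed noise level makes the problem almost exponential. For the lower bound we construct two convex bodies of very different volumes whose noisy images nearly coincide. The same construction gives the corresponding law for missing coordinates. It also yields bodies of different volumes whose moments nearly agree up to an almost linear order.
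\end{abstract}

\section{Introduction}

Inferring the size of a region from points scattered over it is a basic task of geometric statistics, and convexity is the best understood assumption under which it can be solved. For exact observations in a fixed dimension $d$, the minimax theory goes back to \cite{KT} and \cite{Gay}. \cite{BR} attain the optimal rate $n^{-(d+3)/(2d+2)}$ over all convex bodies with a nearly unbiased multiple of the volume of the convex hull. Much less is known when the points carry measurement errors or the dimension is large. Under Gaussian errors and for fixed $d$, \cite{BKY} show that the body itself can only be recovered at a logarithmic rate. In high dimension, \cite{DFK} approximate the volume in polynomial time from membership queries, and Lov\'asz asked whether random points can replace the queries. \cite{Eld} proved that they cannot: $\exp(d^{\varepsilon})$ points are too few, for some unspecified $\varepsilon>0$. For learning the body rather than its volume, \cite{GR} give the lower bound $\exp(c\sqrt d)$. We know of no published matching bounds for the volume in high dimension, with or without noise.

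This paper gives such bounds for noisy data. We observe
\begin{equation}\label{model}
Y_i=X_i+\sigma Z_i,\qquad X_i\sim U(C),\quad Z_i\sim N(0,I_d),\qquad i=1,\dots,n,
\end{equation}
where all $X_i,Z_i$ are independent and $\sigma$ is known. A Poisson sample of unknown intensity takes this form after conditioning on its size. The noise level has a meaning only relative to the spread of $C$. We therefore work in the class $\C_d$ of convex bodies for which the covariance matrix of $U(C)$ lies between $I_d$ and $2I_d$. Every convex body has an affine image in $\C_d$, and nothing is assumed about the boundary.

Let $n_d(\sigma)$ be the smallest sample size for which some estimator is within a factor $2$ of the volume $|C|$ with probability at least $2/3$, for every $C\in\C_d$. Our main result is that, for large $d$,
\begin{equation}\label{main}
\frac{\sigma d}{\log^{74}d}\ \le\ \log n_d(\sigma)\ \lesssim\ \sigma d\,\log^4d,
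\qquad d^{-1/2}\le\sigma\le1 .
\end{equation}
So the sample size passes from $\exp(d^{1/2+o(1)})$ at $\sigma=d^{-1/2}$ to $\exp(d^{1+o(1)})$ at any fixed noise level, however small.

The upper bound, Theorem~\ref{upper}, is the easier half. The estimator looks for a probability density of low complexity that lies inside $C$ with a margin for the noise, and it achieves relative error $1/d$.

The main work is the lower bound, Theorem~\ref{lower}, which holds even if an error by a factor $\exp(d^{o(1)})$ is tolerated. As in \cite{Eld}, we change the volume while almost preserving the normalised density that the statistician sees. There, the difference is concealed by random caps which a small sample never meets twice. Here, the statistician may know both candidate bodies in advance, and only the noise conceals the difference (Theorem~\ref{pair}). This is achieved by making the boundary rough on a hierarchy of scales. What a correction on one scale leaks through the noise is cancelled on the better hidden scales. The tools are collected in Section~\ref{digression}. Section~\ref{further} treats missing coordinates and moments, and an approximation lemma is proved in the Appendix.

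Three limitations should be noted. The estimator is not computationally efficient. The powers of $\log d$ are not optimised, so that \eqref{main} is an asymptotic statement. For $\sigma<d^{-1/2}$ the upper bound $\exp(O(\sqrt d\log^4d))$ persists, but our lower bound does not match it.

\section{Digression on erasures and Gumbel fields}\label{digression}

Throughout, $d$ exceeds a universal constant. The letter $c$ denotes positive universal constants that may change from line to line. The constants in $\lesssim$ and $O(\cdot)$ are universal as well.

Let $Q=[-1,1]^d$, $0<h\le1/4$ and $0<p\le1$. The \emph{erasure channel} acts independently on the coordinates of $x\in Q$. If $|x_i|\ge1-h$, then with probability $p$ it outputs a symbol that records only the sign of $x_i$. In all other cases it outputs $x_i$. For a convex body $K\subseteq Q$, let $P_K$ be the law of the output when the input has law $U(K)$.

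\begin{lemma}\label{domination}
For $p=1/5$ and $\sigma'\ge h$, the Gaussian observation $x+\sigma'Z$ is a randomisation of the output of the erasure channel.
\end{lemma}

\begin{proof}
It suffices to treat one coordinate and $\sigma'=h$. For $x\in[1-h,1]$ the density of $N(x,h^2)$ exceeds $1/(5h)$ on $[1-h,1]$. Hence $N(x,h^2)=\frac15U([1-h,1])+\frac45\nu_x$ for a probability measure $\nu_x$. Draw from the first component if the symbol $+$ is received, and from $\nu_x$ if such an $x$ is received. The negative side is symmetric. For $|x|<1-h$, draw from $N(x,h^2)$.
\end{proof}

In this section and in Section~\ref{seclower}, $X$ is uniform on $Q$ and $\Ob$ is its output. For bounded complex functions $f$ on $Q$ we use the seminorm
\[
\no f=\E\big|\E[f(X)\mid\Ob]\big| .
\]
Independence of the coordinates and Jensen's inequality give:
\begin{itemize}
\item[(N1)] $|\E f|\le\no f\le\E|f|$;
\item[(N2)] $\no{f_1f_2}=\no{f_1}\no{f_2}$ if $f_1,f_2$ depend on disjoint sets of coordinates;
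\item[(N3)] $\no f\le\E\no{f(\cdot,X'')}$ for any splitting $x=(x',x'')$ of the coordinates.
\end{itemize}

Next we define random functions that the channel hides well. Put
\[
\varphi_i=(|x_i|-1+h)_+/h\in[0,1].
\]
A \emph{block} is a set of $q$ coordinates, together with independent standard exponential variables $\xi_v$, $v\in\{0,1\}^q$. With $\varphi=(\varphi_i)$ restricted to the block, set
\[
W=\max_v\big(\langle v,\varphi\rangle-\log\xi_v\big)-q\log2,\qquad
\Lambda=\sum_i\log\frac{1+e^{\varphi_i}}2,\qquad G=W-\Lambda .
\]
Both $W$ and $\Lambda$ are convex in $\varphi$, with partial derivatives in $[0,1]$. The weights $w_v=2^{-q}e^{\langle v,\varphi\rangle-\Lambda}$ sum to one, and $e^{-G}=\min_v\xi_v/w_v$. So at every fixed point $x$, the variable $G$ has the standard Gumbel law $\nu$. This is the familiar Gumbel-max identity, see e.g.\ \cite{HJ}. Expectation over the variables $\xi_v$ is written $\EE$.

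\begin{lemma}\label{hiding}
Let $f:\R\to\mathbb C$ be bounded with $\int f\,d\nu=0$, and let $s=1+i\omega$, $\omega\in\R$. Then
\[
\EE\,\no{f(G)e^{-s\Lambda}}\le2\su f\,e^{-c\,phq}\,\E e^{-\Lambda}.
\]
\end{lemma}

\begin{proof}
Assume $\su f=1$. Let $x,x'$ be two points, with weights $w,w'$ and values $G,G'$. Put $A=\{v:w_v\ge w_v'\}$ and
\[
\tilde G=\max_{v\in A}\log(w_v/\xi_v),\qquad \tilde G'=\max_{v\notin A}\log(w'_v/\xi_v),
\]
with the convention $f(-\infty)=0$. These variables are independent. The probabilities of $G\ne\tilde G$ and of $G'\ne\tilde G'$ add up to $\sum_v\min(w_v,w_v')$. As $\EE f(G)=0$, we obtain
\[
\big|\EE f(G)\overline{f(G')}\big|\le4\sum_v\min(w_v,w'_v)\le4\sum_v\sqrt{w_vw_v'}=4\prod_i\beta(\varphi_i,\varphi_i').
\]
Here $\beta(t,t')=(1+e^{(t+t')/2})/\sqrt{(1+e^t)(1+e^{t'})}\le1$, with equality only for $t=t'$.

Let $\pi$ be the product law with density $e^{-\Lambda}/\E e^{-\Lambda}$. Under $\pi$, a coordinate is erased with probability at least $ph/e$. Given an erasure, $\varphi_i$ has density proportional to $1/(1+e^t)$ on $[0,1]$. For two inputs that are conditionally independent given $\Ob$, the factors $\beta(\varphi_i,\varphi_i')$ are therefore independent with mean at most $1-c\,ph$. Consequently,
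\[
\EE\,\E_\pi\big|\E_\pi[f(G)e^{-i\omega\Lambda}\mid\Ob]\big|^2\le4(1-c\,ph)^q .
\]
Since $\no{f(G)e^{-s\Lambda}}=\E e^{-\Lambda}\cdot\E_\pi|\E_\pi[f(G)e^{-i\omega\Lambda}\mid\Ob]|$, the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Upper bound: densities inside the body}

In the model \eqref{model}, the density of $Y_1$ is at most $1/|C|$. Hence $\E f(Y_1)\le1/|C|$ for every probability density $f$, with near equality if $f$ lies well inside $C$. This suggests maximising the empirical mean over a finite family of densities.

\begin{theorem}\label{upper}
There is a universal constant $c_*$ such that for $0\le\sigma\le1$ and $\log n\ge c_*(\sqrt d+\sigma d)\log^4d$ some estimator $\hat\vartheta$ satisfies
\[
\sup_{C\in\C_d}\P_C\Big(\Big|\frac{\hat\vartheta}{|C|}-1\Big|>\frac1d\Big)\le\frac1d .
\]
\end{theorem}

\begin{remark}
The proof uses two external results. By \cite{BK}, every isotropic log-concave vector $X$ in $\R^d$ and every gauge $\|\cdot\|$ satisfy $\E\|Z\|\lesssim\log d\cdot\E\|X\|$, where $Z$ is standard Gaussian. By \cite{Bre} and \cite{McC}, there is a convex function whose gradient $T$ maps the standard Gaussian density $\gamma$ to $U(C)$, and whose Alexandrov Hessian $H$ satisfies $\det H=|C|\gamma$ almost everywhere. The use of Hermite truncation to control complexity is familiar from \cite{KOS}.
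\end{remark}

\begin{proof}
Let $b$ be the barycentre of $C$. After subtracting the mean of the first $d^3$ observations and discarding them, we may assume $|b|\le1/2$, outside an event of probability $O(d^{-2})$.

The body $C-b$ contains the unit ball \citep{KLS}, so its gauge is $1$-Lipschitz. Together with the maximum entropy property of the Gaussian law, this also gives $d^{-d}\le|C|\le(4\pi e)^{d/2}$. The covariance $\Sigma$ is at least $I_d$, so Jensen's inequality and the bound of Bizeul and Klartag yield $\E\|Z\|_{C-b}\le\E\|\Sigma^{1/2}Z\|_{C-b}\lesssim\log d$. By Gaussian concentration,
\begin{equation}\label{ell}
\P\big(Z\notin\ell\,(C-b)\big)\le d^{-2},
\end{equation}
where $\ell$ is a suitable universal multiple of $\log d$.

\emph{Case $\sigma\le1/(4\ell)$.} Adding noise if necessary, we assume $\sigma\ge d^{-1/2}$. Put $r=e^{-\sigma}$ and
\[
T_\sigma(z)=\E\,T\big(rz+\sqrt{1-r^2}\,Z\big)\in C .
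\]
This is a smooth gradient map. The distributional Hessian of a convex function dominates its Alexandrov Hessian. Concavity of $\log\det$ therefore gives
\[
\log\det\nabla T_\sigma(z)\ge d\log r+\E\log\big(|C|\,\gamma(rz+\sqrt{1-r^2}\,Z)\big)\ge\log\big(|C|\gamma(z)\big)-2\sigma d .
\]
So $T_\sigma$ is injective, and $T_\sigma(Z)$ has density at most $e^{2\sigma d}/|C|$.

For a map $S:\R^d\to\R^d$, let $f_S$ be the density of $S(Z)+\sigma Z'$, where $Z'$ is an independent copy of $Z$. Take $S=b+(1-2\sigma\ell)(T_\sigma-b)$. Then convexity and \eqref{ell} give
\[
f_S\le L_0:=\frac{e^{6\sigma\ell d}}{|C|},\qquad
\E f_S(Y_1)=\frac{\P(S(Z)+\sqrt2\,\sigma Z'\in C)}{|C|}\ge\frac{1-d^{-2}}{|C|}.
\]

In $L^2(\gamma)$ the map $S$ has norm at most $2\sqrt d$. Its Hermite expansion beyond degree $k=\lceil5\sqrt d\log d\rceil$ has norm at most $e^{-k\sigma}\sqrt{2d}\le d^{-4}$. Let $\mathcal S$ be a $d^{-4}$-net of the ball of radius $2\sqrt d$ in the space of polynomial maps of degree at most $k$. This space has dimension at most $d(d+1)^k$, so we can arrange $\log\log\#\mathcal S\lesssim\sqrt d\log^2d$. Some $S'\in\mathcal S$ satisfies
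\[
\|f_S-f_{S'}\|_{L^1}\le\E|S(Z)-S'(Z)|/\sigma\le d^{-2}.
\]

Define
\[
\hat u=\max_{S'\in\mathcal S}\ \max_{L=2^j,\ |j|\le d^2}\Big\{\frac1n\sum_{i=1}^n\min\big(f_{S'}(Y_i),L\big)-Ln^{-1/4}\Big\}.
\]
By Hoeffding's inequality and a union bound, all these averages are within $Ln^{-1/4}$ of their means with probability at least $1-d^{-2}$. On this event $\hat u\le1/|C|$. Choosing $S'$ as above and $L\in[L_0,2L_0]$, we also get
\[
|C|\,\hat u\ge1-2d^{-2}-4e^{6\sigma\ell d}n^{-1/4}\ge1-3d^{-2}.
\]
Thus $\hat\vartheta=1/\hat u$ has the required property.

\emph{Case $\sigma>\tau:=1/(4\ell)$.} Let $\gamma_t$ be the density of $tZ$, put $\Omega=\sqrt{d\log d}/\tau$, and use the deconvolution kernel
\[
f(y)=(2\pi)^{-d}\int_{|\xi|\le\Omega}\cos\langle\xi,y\rangle\,e^{(\sigma^2-\tau^2)|\xi|^2/2}\,d\xi .
\]
Then $|f*\gamma_\sigma-\gamma_\tau|\le\tau^{-d}\,\P(|Z|^2>d\log d)\le d^{-2}/|C|$. Moreover, $\P(\tau Z\in C)\ge1-d^{-2}$ by \eqref{ell} and $|b|\le1/2$. Hence $|C|\,\E f(Y_1)=1+O(d^{-2})$, while $|C|\su f\le\exp(O(d\log^3d))$. In this case $\sigma d\log^4d\gtrsim d\log^3d$. By Chebyshev's inequality, $\hat\vartheta=n/\sum_if(Y_i)$ has the required property.
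\end{proof}

\section{Lower bound: two bodies with nearly the same noisy image}\label{seclower}

\begin{theorem}\label{lower}
Let $0<\sigma\le1$, $\Delta\ge1$ and $\sigma d\ge20\Delta\log^{80}d$. Suppose that an estimator in the model \eqref{model} is within a factor $e^\Delta$ of $|C|$ with probability at least $2/3$, for all $C\in\C_d$. Then
\[
\log n\ge\frac{\sigma d}{\Delta\log^{74}d}.
\]
\end{theorem}

Together with Theorem~\ref{upper}, this proves \eqref{main}. We derive it from a geometric statement. Call a convex body $K$ \emph{admissible} if it is invariant under sign changes of the coordinates, $(1-h)Q\subseteq K\subseteq Q$, and $\sqrt6\,K\in\C_d$. We write $\kappa=phd$.

\begin{theorem}\label{pair}
If $\Delta\ge1$ and $\kappa\ge\Delta\log^{80}d$, there are admissible bodies $K_0,K_1$ with
\[
|K_1|>e^{2\Delta}|K_0|,\qquad \TV(P_{K_0},P_{K_1})\le\exp\Big(-\frac{\kappa}{\Delta\log^{73}d}\Big).
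\]
\end{theorem}

\begin{remark}
A bounded number of exact observations distinguishes these two bodies, since most of $K_1$ lies outside $K_0$. The difficulty is entirely due to the channel.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{lower}]
Take $h=\sigma/4$, $p=1/5$ and $C_i=\sqrt6\,K_i$. The estimator yields a test between $C_0$ and $C_1$ with both error probabilities at most $1/3$. Since $\sigma/\sqrt6\ge h$, Lemma~\ref{domination} gives $n\TV(P_{K_0},P_{K_1})\ge1/3$. Now apply Theorem~\ref{pair}.
\end{proof}

It is enough to produce a small gap in volume, because products amplify it.

\begin{proposition}\label{small}
Let $R=\lceil\log^9d\rceil$ and $\eta=c_1R^{-3}$, where $c_1>0$ is a sufficiently small universal constant. If $\kappa\ge R^5$, there are admissible bodies $K_0,K_1$ with
\[
|K_1|\ge(1+\eta/2)|K_0|,\qquad\TV(P_{K_0},P_{K_1})\le e^{-\kappa/(5R^5)} .
\]
\end{proposition}

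\begin{proof}[Proof of Theorem~\ref{pair}]
Let $k=\lceil8\Delta/\eta\rceil\lesssim\Delta\log^{27}d$ and $d'=\lfloor d/k\rfloor$. Then $phd'\gtrsim\kappa/(\Delta\log^{27}d)\ge\log^{53}d$, so Proposition~\ref{small} applies in dimension $d'$. Take the $k$-th Cartesian powers of the resulting bodies and multiply both by $[-1,1]^{d-kd'}$. The products are admissible. Their volume ratio is at least $(1+\eta/2)^k>e^{2\Delta}$, and the total variation distance is at most $k\exp(-c\kappa/(\Delta\log^{72}d))$.
\end{proof}

The rest of this section proves Proposition~\ref{small}. The bodies will be sublevel sets $\{\Psi_i\le T\}$ of convex functions. We shall make $e^{-s\Psi_1}$ close to $(1+\eta)e^{-s\Psi_0}$ in $\no\cdot$ on the line $s=1+i\omega$, and then invert the Laplace transform. Perturbing $\Psi_0$ in the right way would be easy if the perturbation could depend on $s$. The point of the construction is to remove this dependence.

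\paragraph{Fixed ingredients.}
Let $\psi(t)=\log(1+e^t)$ and $J=[-1,1]$. Fix a smooth function $\rho\ge0$, $\rho\not\equiv0$, supported in $J$. Fix also a smooth, nondecreasing, nonconstant $\chi:\R\to[-1,1]$ such that $\chi'$ is supported in $J$ and $\int\chi e^{-\psi}d\nu=0$. Put
\[
\hat\nu(s)=\int e^{-s\psi}d\nu,\qquad\hat\rho(s)=\int e^{-s\psi(t)}\rho'(t)\,dt,\qquad
\mu(s)=\frac1{\hat\nu(s)}\int\chi e^{-s\psi}d\nu .
\]
These functions are holomorphic near $s=1$. We have $\mu(1)=0$, and $\mu'(1)<0$ because $\chi$ and $\psi$ both increase. Also $\hat\rho(1)=\int\psi'e^{-\psi}\rho\,dt>0$. By the inverse function theorem there are a universal $a\in(0,1/6]$ and a bounded holomorphic function $g$ on $\{|z|\le6a\}$, real on the real axis, such that
\begin{equation}\label{defg}
g(\mu(s))\,\hat\rho(s)=\hat\nu(s)\qquad\text{for $s$ near }1 .
\end{equation}
Choose $\omega_0=cR^{-1/2}$ so that \eqref{defg} and $|\mu(s)|\le R^{-1/2}$ hold for $s=1+i\omega$, $|\omega|\le\omega_0$.

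Let $\Phi$ be the distribution function of $\nu$. For $|u|\le c$, the function $\Phi+u\rho$ is a distribution function with positive density. Define $\theta(t,u)$ by $(\Phi+u\rho)(\theta(t,u))=\Phi(t)$. The map $\theta$ is smooth, equals $t$ if $u=0$ or $t\notin J$, and satisfies
\begin{equation}\label{theta}
\int e^{-s\psi(\theta(t,u))}\,\nu(dt)=\hat\nu(s)+u\hat\rho(s).
\end{equation}
The right side is exactly linear in $u$, so no higher-order terms will have to be controlled.

\paragraph{The hierarchy.}
Let $M\ge0$ be the largest integer with $R^{M+5}\le\kappa$. Then $M+1\le\log d$, and $D:=R^{M+1}\ge\max(R,\kappa/R^5)$. For $m=0,\dots,M$ put
\[
N_m=R^{m+3},\qquad k_m=R^m,\qquad q_m=\Big\lfloor\frac d{3(M+1)N_m}\Big\rfloor .
\]
\emph{Level} $m$ consists of $N_m$ blocks of $q_m$ coordinates each. Let $\B$ be the set of all these blocks. We add one distinguished block $*$ of $\lfloor d/3\rfloor$ coordinates. All blocks are disjoint and carry independent variables $\xi_v$. At least $d/3$ coordinates remain, and $U$ denotes the sum of their $\varphi_i$.

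Since $phq_m\ge RD/(3k_m\log d)-1$, the constant $c$ of Lemma~\ref{hiding} satisfies
\begin{equation}\label{strength}
4e^{-c\,phq_m}/\hat\nu(1)\le e^{-D/k_m}\le e^{-R}.
\end{equation}
Thus low levels have few, well hidden blocks, and high levels have many, less well hidden ones.

Let $V=\sum_{b\in\B}(\psi(G_b)+\Lambda_b)$. Fix $s=1+i\omega$ with $|\omega|\le\omega_0$, and write $\mu=\mu(s)$. For a bounded deterministic function $F$ of $y\in[-1,1]^\B$, define the seminorm
\[
\langle F\rangle_s=\EE\,\no{F\big((\chi(G_b))_{b\in\B}\big)\,e^{-sV}}\Big/\,\EE\,\E e^{-V}.
\]
By (N1), $\langle F\rangle_s\le\su F$. Suppose that $S$ is a set of blocks of level $m$ and that $H$ does not depend on $(y_b)_{b\in S}$. Then
\begin{equation}\label{key}
\Big\langle H\prod_{b\in S}(y_b-\mu)\Big\rangle_s\le\su H\,e^{-|S|D/k_m}.
\end{equation}
Indeed, (N2) and independence split off the blocks in $S$. To each of them we apply Lemma~\ref{hiding} with $f=(\chi-\mu)e^{-s\psi}$, and then \eqref{strength}. The remaining factor is bounded by (N1).

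By \eqref{key}, the variable $y_b$, which does not depend on $s$, can stand in for $\mu(s)$ at a small cost. We want a stand-in for $g(\mu(s))$. A function is called \emph{multi-affine} if it is affine in each variable, and $\one$ denotes the vector of ones. The following lemma is proved in the Appendix.

\begin{lemma}\label{approx}
There are real multi-affine functions $F_m$ on $[-1,1]^{N_m}$, $0\le m\le M$, with $\su{F_0}\lesssim1$ and $\su{F_m}\lesssim2^{-Rk_m}$ for $m\ge1$, such that
\[
\Big|g(z)-\sum_{m=0}^MF_m(z\one)\Big|\lesssim2^{-RD}\qquad\text{for complex }|z|\le R^{-1/2}.
\]
\end{lemma}

\begin{lemma}\label{standin}
There is a real multi-affine function $\delta$ on $[-1,1]^\B$, not depending on $s$, such that $|\delta|$, $|\nabla\delta|$ and $\|\nabla^2\delta\|_{\rm op}$ are $O(R^3)$ and
\[
\langle\delta-g(\mu(s))\rangle_s\lesssim e^{-D/2}\qquad\text{for all }|\omega|\le\omega_0 .
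\]
\end{lemma}

\begin{proof}
Let $B_m=\prod_{j\le m}(3d)^{k_j-1}\le(3d)^{2k_m}$. We claim that for every real multi-affine function $F$ of the variables of level $m$ there is a real multi-affine function $F^\sharp$ of the variables of levels $0,\dots,m$, not depending on $s$, with $\su{F^\sharp}\le B_m\su F$ and
\begin{equation}\label{induct}
\big\langle H\cdot(F^\sharp-F(\mu\one))\big\rangle_s\le(m+1)B_m\,e^{-D/2}\,\su F\su H
\end{equation}
for every bounded $H$ that depends only on levels above $m$.

We use induction on $m$. Taylor's formula is exact for multi-affine functions:
\[
F(\mu\one)=\sum_S\partial_SF(y)\prod_{b\in S}(\mu-y_b),
\]
where $S$ runs over the subsets of level $m$. The mixed derivative $\partial_SF$ does not depend on $(y_b)_{b\in S}$. It satisfies $\su{\partial_SF}\le\su F$, because each derivative is half the difference of the values at $\pm1$. By \eqref{key} and $D/k_m\ge R$, the terms with $|S|\ge k_m$, multiplied by $H$, have total seminorm at most
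\[
\su F\su H\sum_{l\ge k_m}\big(d\,e^{-D/k_m}\big)^l\le\su F\su H\,e^{-D/2}.
\]
The other terms add up to $\sum_{j<k_m}\alpha_j(y)\mu^j$. The $\alpha_j$ are real, multi-affine and independent of $s$, and
\[
\sum_j\su{\alpha_j}\le\su F\sum_{l<k_m}\binom{N_m}l2^l\le(3d)^{k_m-1}\su F .
\]
If $m=0$, then $k_0=1$ and this sum is $F(y)$, so we take $F^\sharp=F$. If $m\ge1$, let $\Pi_j$ be the product of $j$ distinct variables of level $m-1$. These exist because $j<k_m\le N_{m-1}$, and $\Pi_j(\mu\one)=\mu^j$. Put $F^\sharp=\sum_j\alpha_j\Pi_j^\sharp$. Applying the induction hypothesis to $\Pi_j$, with $H\alpha_j$ in place of $H$, proves the claim.

Now regard $F_m$ from Lemma~\ref{approx} as a function of level $m$, and set $\delta=\sum_mF_m^\sharp$. We have $B_0=1$. For $m\ge1$,
\[
B_m\su{F_m}\lesssim(3d)^{2k_m}2^{-Rk_m}\le d^{-4}.
\]
So \eqref{induct} with $H=1$ and Lemma~\ref{approx} give the asserted approximation. Finally, all first and second partial derivatives of a multi-affine function are bounded by its supremum. The term $F_0^\sharp=F_0$ has $R^3$ variables, and the other terms have at most $d$. This gives the bounds on $\delta$.
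\end{proof}

With $\delta$ evaluated at $(\chi(G_b))_{b\in\B}$, define the functions on $Q$
\begin{align*}
\Psi_0&=U+V+\Lambda_*+\psi(G_*),\\
\Psi_1&=U+V+\Lambda_*+\psi\big(\theta(G_*,\eta\delta)\big).
\end{align*}
They are nonnegative, and $|\Psi_1-\Psi_0|\le2$.

\begin{lemma}\label{convex}
If $c_1$ is small enough, then for every realisation of the $\xi_v$, each nonempty set $\{x\in Q:\Psi_i(x)\le T\}$ is an admissible convex body.
\end{lemma}

\begin{proof}
We treat $\Psi_1$; the case of $\Psi_0$ is $\eta=0$. For $t=(t_b)_{b\in\B\cup\{*\}}$ put
\[
\Gamma(t)=\sum_b\psi(t_b)+w\Big(t_*,\eta\,\delta\big((\chi(t_b))_{b\in\B}\big)\Big),\qquad
w(t_*,u)=\psi(\theta(t_*,u))-\psi(t_*).
\]
The function $w$ is smooth and vanishes for $u=0$ and for $t_*\notin J$. By Lemma~\ref{standin}, the second term of $\Gamma$ has gradient and Hessian of norm $O(\eta R^3)=O(c_1)$. Their entries vanish whenever they involve a variable $t_b\notin J$. On $J$ we have $\psi''\ge c$ and $c\le\psi'\le1-c$. For small $c_1$, the function $\Gamma$ is therefore convex, with all partial derivatives in $[0,1]$.

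It follows that
\[
\Psi_1=U+\Gamma\big((W_b-\Lambda_b)_b\big)+\sum_b\Lambda_b
\]
is a convex function of $U$ and the pairs $(W_b,\Lambda_b)$, nondecreasing in each argument. Hence it is convex and nondecreasing in $(\varphi_i)$, and so convex in $x$.

A nonempty sublevel set is thus convex and invariant under sign changes, and it contains $(1-h)Q$. Its covariance matrix is diagonal. Each coordinate has an even density that is nonincreasing on $[0,1]$ and constant on $[0,1-h]$. So all variances lie in $[(1-h)^2/3,\,1/3]\subseteq[1/6,\,1/3]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Let $\Z=\EE\,\E e^{-\Psi_0}$. We first show that
\begin{equation}\label{laplace}
\EE\,\no{e^{-s\Psi_1}-(1+\eta)e^{-s\Psi_0}}\lesssim e^{-D/2}\Z\qquad\text{for all }s=1+i\omega .
\end{equation}

Let $|\omega|\le\omega_0$. Freeze everything outside the block $*$ by (N3). By \eqref{theta}, Lemma~\ref{hiding} applies to $f=e^{-s\psi(\theta(\cdot,u))}-\hat\nu(s)-u\hat\rho(s)$, with $u=\eta\delta$ and with $u=0$. So we may replace $e^{-s\psi(\theta(G_*,\eta\delta))}$ by $\hat\nu(s)+\eta\delta\hat\rho(s)$, and $e^{-s\psi(G_*)}$ by $\hat\nu(s)$, at a cost of $O(e^{-c\kappa}\Z)$. By \eqref{defg}, the function that remains is
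\[
\eta\,\hat\rho(s)\,e^{-s(U+\Lambda_*)}\,\big(\delta-g(\mu(s))\big)\,e^{-sV}.
\]
Lemma~\ref{standin}, (N1) and (N2) now give \eqref{laplace}.

Let $|\omega|>\omega_0$. For a single coordinate,
\begin{align*}
\no{e^{-s\varphi_i}}&=\E e^{-\varphi_i}-ph\Big(\int_0^1e^{-t}dt-\Big|\int_0^1e^{-st}dt\Big|\Big)\\
&\le\big(1-c\,ph\min(\omega^2,1)\big)\,\E e^{-\varphi_i}.
\end{align*}
Splitting off the coordinates of $U$ by (N2), we get $\no{e^{-s\Psi_i}}\lesssim e^{-c\kappa/R}\,\E e^{-\Psi_0}$ for $i=0,1$. As $\kappa/R\ge R^3D$, this completes the proof of \eqref{laplace}.

To invert the transform, put
\[
H_T=\E\big[\one\{\Psi_1\le T\}-(1+\eta)\one\{\Psi_0\le T\}\,\big|\,\Ob\big],\qquad
\hat H(s)=\E\big[e^{-s\Psi_1}-(1+\eta)e^{-s\Psi_0}\,\big|\,\Ob\big].
\]
Then $\int_0^\infty e^{-sT}H_T\,dT=\hat H(s)/s$ and $|\hat H(s)|\lesssim\E[e^{-\Psi_0}\mid\Ob]$. Plancherel's identity, the Cauchy--Schwarz inequality and \eqref{laplace} give
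\begin{equation}\label{planch}
\EE\,\E\Big(\int_0^\infty e^{-2T}H_T^2\,dT\Big)^{1/2}
\lesssim\Z^{1/2}\Big(\int_\R\frac{\EE\,\E|\hat H(1+i\omega)|}{1+\omega^2}\,d\omega\Big)^{1/2}\lesssim e^{-D/4}\Z .
\end{equation}

The ratio $\E e^{-\Psi_0}/\Z$ is a product of independent positive variables of mean one, one for each block. Lemma~\ref{hiding} with $s=1$ and $f=e^{-\psi}-\hat\nu(1)$ shows that each has mean absolute deviation at most $e^{-R}$. Hence $\EE|\E e^{-\Psi_0}/\Z-1|\le de^{-R}$. By Markov's inequality we can fix a realisation of the $\xi_v$ for which $\E e^{-\Psi_0}\ge\Z/2$ and the bound \eqref{planch} holds without $\EE$.

For this realisation let $I=[\Psi_0(0),\Psi_0(0)+d+1]$. Since $\psi(G_b)+\Lambda_b=\log(e^{W_b}+e^{\Lambda_b})$, we have $\Psi_0(0)\le\Psi_0\le\Psi_0(0)+d$. Therefore
\[
\int_Ie^{-T}\,\P(\Psi_0\le T)\,dT\ge\tfrac12\E e^{-\Psi_0}\ge\tfrac14\Z,\qquad
\int_Ie^{-T}\,\E|H_T|\,dT\lesssim\sqrt d\,e^{-D/4}\Z .
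\]
So for some $T\in I$ the sets $K_i=\{x\in Q:\Psi_i(x)\le T\}$ satisfy
\begin{equation}\label{final}
\no{\one_{K_1}-(1+\eta)\one_{K_0}}\le e^{-D/5}\,\P(X\in K_0),
\end{equation}
and $K_0\supseteq(1-h)Q$. By (N1), the ratio $|K_1|/|K_0|$ is within $e^{-D/5}\le\eta/2$ of $1+\eta$. Both sets are admissible by Lemma~\ref{convex}. Finally, $P_{K_i}$ has density $\E[\one_{K_i}\mid\Ob]/\P(X\in K_i)$ with respect to the law of $\Ob$. Hence \eqref{final} gives $\TV(P_{K_0},P_{K_1})\le e^{-D/5}\le e^{-\kappa/(5R^5)}$.
\end{proof}

\section{Missing coordinates and moments}\label{further}

The lower bound uses the Gaussian law only through Lemma~\ref{domination}. Up to constants, it therefore holds for any independent coordinate errors with density at least $c/\sigma$ on $[-\sigma,\sigma]$, such as uniform or Laplace errors.

Another common defect of data is that each coordinate of each point is missing, independently with probability $p$. Let $n_d^{\rm mis}(p)$ be the analogue of $n_d(\sigma)$ in this model. It turns out that discarding every incomplete observation is optimal, up to logarithms in the exponent.

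\begin{corollary}
For $d^{-1/2}\le p\le1/2$,
\[
\frac{pd}{\log^{74}d}\le\log n_d^{\rm mis}(p)\lesssim pd\log^4d .
\]
\end{corollary}

\begin{proof}
An observation is complete with probability $(1-p)^d\ge e^{-2pd}$. Theorem~\ref{upper} with $\sigma=0$, applied to the complete observations, gives the upper bound. For the lower bound take $h=1/4$. Declare each erased coordinate missing, and each coordinate with $|x_i|<3/4$ missing with probability $p$. This turns the output of the erasure channel into an observation of the present model. Theorem~\ref{pair} with $\Delta=1$ and the testing argument for Theorem~\ref{lower} finish the proof.
\end{proof}

The construction also shows how little low-order statistics say about the volume.

\begin{corollary}
Let $1\le\Delta\le d/(8\log^{80}d)$ and $k=\lfloor d/(\Delta\log^{74}d)\rfloor$. There are convex bodies $K_0,K_1$ between $\frac34Q$ and $Q$, with $|K_1|>e^{2\Delta}|K_0|$, such that
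\[
\Big|\frac1{|K_0|}\int_{K_0}f-\frac1{|K_1|}\int_{K_1}f\Big|\le d^{-k/10}
\]
for every measurable $f:Q\to[-1,1]$ that depends on at most $k$ coordinates. In particular, this holds for every monomial of degree at most $k$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{pair} with $h=1/4$ and $p=1/2$, and pass to missing data as above. The total variation distance is at most $d^{-k/8}$. Suppose that $f$ depends on $j\le k$ coordinates. The statistic that equals $2^jf$ if none of them is missing, and zero otherwise, is unbiased for the mean of $f$. So the two means differ by at most $2^{k+1}d^{-k/8}\le d^{-k/10}$.
\end{proof}

\section{Appendix}

\subsection{Proof of Lemma~\ref{approx}}

Put $\varrho=2\sqrt{e/R}$ and $\varepsilon=a/(M+1)\ge a/\log d$. Let $\Omega(b)$ be the closed complex $\varrho$-neighbourhood of $[-b,b]$. We use Bernstein's classical growth estimate: a polynomial of degree at most $n$ that is bounded by $1$ on $[-b,b]$ has modulus at most
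\begin{equation}\label{growth}
\exp\big(n\sqrt{2t/b}\big)\qquad\text{at distance $t$ from }[-b,b].
\end{equation}

The next lemma represents a polynomial by a bounded multi-affine function, with an exponentially small remainder on a slightly smaller domain. The bound on elementary symmetric polynomials in its proof is of the type given by \cite{GY}.

\begin{lemma}\label{polar}
Let $a+\varepsilon\le b\le2a$, $n\ge1$ and $N=Rn$. Let $r$ be a real polynomial of degree at most $n$ with $|r|\le A$ on $\Omega(b)$. Then there is a real multi-affine function $F$ on $[-1,1]^N$ with $\su F\le2A$ and
\[
|F(z\one)-r(z)|\le Ae^{-n}\qquad\text{for }z\in\Omega(b-\varepsilon).
\]
\end{lemma}

\begin{proof}
Let $P$ be the unique symmetric multi-affine function of $N$ variables with $P(z\one)=r(z)$. For $y\in\{\pm1\}^N$ with mean $\bar y$, put $v=y-\bar y\one$. Expanding $r$ about $\bar y$ gives
\[
P(y)=\sum_{l=0}^n\frac{r^{(l)}(\bar y)}{l!}\,\frac{e_l(v)}{\binom Nl},
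\]
where $e_l$ is the $l$-th elementary symmetric polynomial. Since $\sum_jv_j=0$ and $\sum_jv_j^2\le N$, every complex $\zeta$ satisfies
\[
\Big|\prod_j(1+\zeta v_j)\Big|^2=\prod_j\big(1+2v_j\operatorname{Re}\zeta+|\zeta|^2v_j^2\big)\le e^{N|\zeta|^2}.
\]
Cauchy's estimate on $|\zeta|=\sqrt{l/N}$ yields $|e_l(v)|\le(eN/l)^{l/2}$. Hence $|e_l(v)|/\binom Nl\le(el/N)^{l/2}\le(\varrho/2)^l$ for $1\le l\le n$. A second use of Cauchy's estimate gives
\[
|P(y)|\le2\max_{|z-\bar y|\le\varrho}|r(z)| .
\]
This is at most $2A$ if $|\bar y|\le b$. By \eqref{growth} it is at most $Ae^{O(n)}$ for every $y\in\{\pm1\}^N$.

Let $F$ be the multi-affine function that equals $P(y)\one\{|\bar y|\le b\}$ on $\{\pm1\}^N$. Then $\su F\le2A$. For real $|z|\le b-\varepsilon$, let $Y$ have independent $\pm1$ coordinates of mean $z$. Then $F(z\one)=\E F(Y)$ and $r(z)=\E P(Y)$, so Hoeffding's inequality gives
\[
|F(z\one)-r(z)|\le A\exp\big(O(n)-N\varepsilon^2/2\big).
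\]
The difference is a polynomial of degree at most $N$. By \eqref{growth}, passing to $\Omega(b-\varepsilon)$ costs a factor $\exp(O(N\sqrt\varrho))$. Both $n/N=1/R$ and $\sqrt\varrho\lesssim\log^{-9/4}d$ are $o(\varepsilon^2)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{approx}]
Let $g_m$ be the Taylor polynomial of $g$ at $0$ of degree $R^{m+2}$. Then $|g-g_m|\lesssim2^{-R^{m+2}}$ on $\{|z|\le3a\}$, and this disc contains $\Omega(2a)$. Put $b_m=2a-m\varepsilon$ and $r_0=g_0$.

Suppose that $r_m$ is a real polynomial of degree at most $R^{m+2}$, and let $A_m$ be its maximum modulus on $\Omega(b_m)$. Lemma~\ref{polar} with $n=R^{m+2}$ provides a function $F_m$ of $N_m$ variables with $\su{F_m}\le2A_m$. Define
\[
r_{m+1}(z)=r_m(z)-F_m(z\one)+g_{m+1}(z)-g_m(z).
\]
This polynomial has degree at most $R^{m+3}$, and
\[
A_{m+1}\le A_me^{-R^{m+2}}+O\big(2^{-R^{m+2}}\big).
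\]
Since $A_0\lesssim1$, it follows that $A_m\lesssim2^{-R^{m+1}}=2^{-Rk_m}$ for $m\ge1$. Finally,
\[
g(z)-\sum_{m=0}^MF_m(z\one)=r_{M+1}(z)+g(z)-g_{M+1}(z).
\]
The right side is $O(2^{-R^{M+2}})=O(2^{-RD})$ on $\Omega(a)$, which contains the disc of radius $R^{-1/2}$.
\end{proof}

\end{document}
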